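\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\wis}[1]{\mathtt{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ab}{\mathbb{A}^{\bullet}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Fl}{\mathcal{P}}
\newcommand{\Kl}{\mathcal{K}}
\newcommand{\Jt}{\mathcal{J}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Rational components and matrix invariants]{Rational components for the modular group and matrix invariants of composite size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
A component $\wis{iss}_{\beta}~\Gamma_0$ of the character variety of $\Gamma_0=PSL_2(\Z)$ containing a simple representation is known to be unirational, and to be rational if the greatest common divisor $h$ of $\beta$ is at most $5$. We prove that it is rational for
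\[
h = 6,\,10,\,12,\,15,\,20,\,30,\,42,\,60,\,70,\,84,\,105,\,140,\,210,\,420 .
\]
Equivalently, the complex generic division algebras of these degrees have rational center. The same holds for all but finitely many components with $h=7,14,21,28,35$. The main step is to remove the word `stable' from the Katsylo--Schofield reduction of matrix invariants to prime power sizes, for all sizes not divisible by $8$.
\end{abstract}

\maketitle

Consider the $18$-dimensional representations of the modular group $\Gamma_0 = C_2 \ast C_3$ in which the generator of order two has eigenspaces of dimensions $12$ and $6$, and the generator of order three has three eigenspaces of dimension $6$. Their isomorphism classes depend on $37$ parameters. Can one choose $37$ free parameters so that a general representation occurs exactly once? This is the smallest instance of the rationality problem for representations of $\Gamma_0$ left open by the results recalled below, and we will see that the answer is yes.

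The variety $\wis{iss}_n~\Gamma_0$ of semi-simple $n$-dimensional complex representations has one component $\wis{iss}_{\beta}~\Gamma_0$ for each vector $\beta=(a,b;x,y,z)$ of eigenspace dimensions. Lieven Le Bruyn proved in \cite[Thm. 1]{LB1} that a component containing a simple representation is dominated by a rational variety of the same dimension. He used such families to separate three string braids from their reverses, and in \cite{LB2} wrote them down for all $n$. These parametrizations are generically finite. We ask for birational ones.

Let $X_{h,p}$ be the quotient variety of $p$-tuples of $h \times h$ matrices under simultaneous conjugation, and put $X_h = X_{h,2}$. The function field of $X_h$ is the center of the generic division algebra of degree $h$. By work of Bruce Westbury \cite{Westbury} and Aidan Schofield \cite{Schofield}, a component as above is birational to some $X_{h,p}$ with $h=\gcd(\beta)$. Rationality of $X_h$ is due to Claudio Procesi for $h=2$ \cite{Procesi}, to Edward Formanek for $h=3,4$ \cite{Formanek3,Formanek4}, and, very recently, to Pieter Belmans for $h=5$ \cite{Belmans}. To our knowledge no other case was known, see the history in \cite{Belmans}.

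More is known if one may add variables. Christine Bessenrodt and Le Bruyn proved that $X_5$ and $X_7$ are stably rational \cite{BessLB}. Pavel Katsylo \cite{Katsylo} and Schofield \cite{SchofieldComp}, see also David Saltman \cite{Saltman}, showed that $X_{rs}$ is stably birational to $X_r \times X_s$ for coprime $r$ and $s$. Thus $X_h$ is stably rational when $h$ divides $420$. We will prove

\begin{theorem} \label{main}
Assume that $\wis{iss}_{\beta}~\Gamma_0$ contains a simple representation and let $h=\gcd(\beta)$. Then $\wis{iss}_{\beta}~\Gamma_0$ is a rational variety if $h$ divides $60$, and also if $h$ divides $420$ and $\dim \wis{iss}_{\beta}~\Gamma_0 \geq 1723$.

In particular, for every divisor $h$ of $420$ other than $7,14,21,28,35$, all these components are rational, and so is $X_h$. For those five values, at most finitely many components are not rational.
\end{theorem}

The cases $h \leq 5$ are the results just quoted. The others rest on the following birational form of the Katsylo--Schofield reduction, which occupies sections one to four.

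\begin{theorem} \label{product}
Let $h=q_1 \cdots q_k$ be the factorization of $h$ into powers of distinct primes and let $p \geq 2$. If $8$ does not divide $h$, or if $p \geq 3$, then $X_{h,p}$ is birational to the product of $X_{q_1} \times \hdots \times X_{q_k}$ with an affine space.
\end{theorem}

The difficulty is that no variety in the proof may have dimension larger than $\dim X_h = h^2+1$. At the outset only $2h$ or $3h$ of these variables are visibly free. We spend them on a small Grassmannian, which frees about $h^2/2$ further variables, and these suffice to separate the primary parts of the Brauer class. In section five we bound the number of variables needed to make $X_7$ rational. The last section contains the proof of theorem~\ref{main} and its consequences for the braid group $B_3$.

Rationality of all components containing simples is equivalent to rationality of all $X_h$, and we do not settle this. In particular $X_7$ and $X_8$ remain open. By theorem~\ref{product}, the problem for sizes not divisible by $8$ is reduced to that for odd prime powers.

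\section{Matrix invariants and twisted forms}

In this section we pass from $\Gamma_0$ to matrix invariants and collect the standard facts on twisting that we need.

The base change between eigenbases of the two generators of $\Gamma_0$ is a representation, of dimension vector $\beta$, of the complete bipartite quiver $Q_0$ with two sources and three sinks. Westbury showed that this identifies the simple locus of $\wis{iss}_{\beta}~\Gamma_0$ with an open subset of a moduli space of stable $Q_0$-representations, see \cite{Westbury} and \cite[\S 1]{LB1}. For $n>2$ the simple locus is non-empty if and only if $xyz \not= 0$ and $\max(x,y,z) \leq \min(a,b)$. Schofield \cite{Schofield} proved that a moduli space of stable representations of dimension vector $\beta$, for any quiver with Euler form $\chi$, is birational to $X_{h,p}$, where $h=\gcd(\beta)$ and $p=1-\chi(\beta/h,\beta/h)$. Since real and isotropic Schur roots are indivisible, this gives

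\begin{theorem}[Westbury, Schofield] \label{quiver}
If $\wis{iss}_{\beta}~\Gamma_0$ contains a simple representation, it is birational to $X_{h,p}$, where $h=\gcd(\beta)$ and
\[
(p-1)h^2+1 = \dim \wis{iss}_{\beta}~\Gamma_0 = 1+n^2-(a^2+b^2+x^2+y^2+z^2).
\]
If $h>1$, then $p \geq 2$.
\end{theorem}

All fields will contain $\C$, all varieties are irreducible, and quotients are birational quotients. We write $V \approx W$ for birational equivalence. When we compare varieties defined over different finitely generated extensions of a ground field, we compare their function fields over that ground field. The symbol $\Ab$ stands for an affine space of some dimension $\geq 0$, and $\Res$ for Weil restriction, which preserves birational equivalence. Recall that a torus whose character lattice is a permutation lattice is called quasi-trivial. It is rational and all its torsors are trivial.

Let $G$ be a complex linear algebraic group. We call a $G$-variety {\em universally rational} if its twist by any $G$-torsor over any field $F$ is rational over $F$. Linear representations have this property by Hilbert's theorem 90. So the next statement contains the no-name lemma. We refer to \cite{DR} for twisting.

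\begin{lemma} \label{noname}
If $G$ acts generically freely on $V$ and $W$ is universally rational, then
\[
(V \times W)/G \approx V/G \times \A^{\dim W}.
\]
If both $V$ and $W$ are generically free and universally rational, then $V/G \times \A^k \approx W/G \times \Ab$ for all $k \geq \dim W$.
\end{lemma}

\begin{proof}
The generic fibre of $(V \times W)/G \dashrightarrow V/G$ is the twist of $W$ by the generic fibre of $V \dashrightarrow V/G$, which is a $G$-torsor. For the second statement, apply the first to both projections.
\end{proof}

For example, one obtains Procesi's result that $X_{h,p} \approx X_h \times \A^{(p-2)h^2}$.

The order and the index of a class $\alpha \in \Br(F)$ have the same prime factors, and the index divides the degree of any \'etale algebra splitting $\alpha$, see \cite{GS}. If the index divides $m$, we write $\PP^{m-1}(\alpha)$ for the Severi--Brauer variety of dimension $m-1$ and class $\alpha$. Twisting a projection $\PP((\C^m)^k) \dashrightarrow \PP(\C^m)$, which is a vector bundle where it is defined, one finds
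\begin{equation} \label{SB}
\PP^{km-1}(\alpha) \approx \PP^{m-1}(\alpha) \times \A^{(k-1)m}.
\end{equation}

Let $T=T_h$ be the diagonal torus of $PGL_h$, let $\Sigma=\Sigma_h$ be the symmetric group, and let $N = N_h = T \rtimes \Sigma$ be the normalizer of $T$. A $\Sigma$-torsor over $F$ amounts to an \'etale $F$-algebra $L$ of degree $h$, and $W_L$ will denote the corresponding twist of a $\Sigma$-variety $W$. We keep the letter $L$ after extending scalars. The torus $T_L = (\Res_{L/F} \Gm)/\Gm$ is rational, and
\[
H^1(F,T_L) = \Br(L/F),
\]
the group of classes split by $L$. The torsor of class $\alpha$ is an open subset of $\PP^{h-1}(\alpha)$. An $N$-torsor is given by a pair $(L,\alpha)$, and it twists an $N$-variety $W$ into the twist of $W_L$ by the $T_L$-torsor of class $\alpha$.

For an integer $e$, let $W^{[e]}$ be $W$ with the same action of $\Sigma$, but with $t \in T$ acting as $t^e$. The twist of $W^{[e]}$ by $(L,\alpha)$ is the twist of $W$ by $(L,e\alpha)$.

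\begin{lemma} \label{class}
Let $V$ and $V'$ be $N$-varieties on which $T$ acts generically freely. Assume that $\Sigma$ acts faithfully on $V/T \times V'/T$, with invariant field $F$ and associated \'etale algebra $L$. Let $c,c' \in \Br(L/F)$ be the classes of the $T_L$-torsors defined by $V \dashrightarrow V/T$ and $V' \dashrightarrow V'/T$. If $e,e'$ are coprime positive integers, then
\[
(V^{[e]} \times V'^{[e']})/N \approx \PP^{h-1}(e'c-ec').
\]
\end{lemma}

\begin{proof}
The generic fibre over $F$ is the quotient of the $(T_L \times T_L)$-torsor of class $(c,c')$ by the subgroup $\{ (t^e,t^{e'}) \}$. This subgroup is the kernel of the surjection $(u,u') \mapsto u^{e'}u'^{-e}$ onto $T_L$.
\end{proof}

\section{Grassmannians and the primary parts of the Brauer class}

In this section and the next two, $h=rs$ with $r,s>1$ coprime and $s$ odd. So $h \geq 6$. We will replace matrices by configurations of $h$ points in $\PP^{r-1} \times \PP^{s-1}$.

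Let $E$ be the torus of all arrays $(y_{ij})_{i \not= j}$ of non-zero numbers, under entrywise multiplication. It contains the subtori
\[
R = \{ y~|~y_{ij}=y_{ji} \} \qquad \text{and} \qquad Z = \{ z~|~z_{ij}z_{ji}=1 \},
\]
both of dimension $h(h-1)/2$. We embed $T$ in $Z \subset E$ by $t \mapsto (t_i/t_j)$. Translation by $T$ and permutation of the indices make $E$ and $Z$ into $N$-varieties. The homomorphism
\begin{equation} \label{half}
E \longrightarrow Z^{[2]}, \qquad y \mapsto (y_{ij}/y_{ji})
\end{equation}
is $N$-equivariant and surjective, with kernel $R$. The tori $E_L$ and $R_L$ are quasi-trivial.

For a divisor $d<h$ of $h$ which is coprime to $h/d$, we put
\[
G_d = \Gr(d,h)^{[h/d]} \qquad \text{and} \qquad C_d = (\PP^{d-1})^h/PGL_d .
\]
Observe that $\dim G_d = d(h-d) \leq h^2/4$. By the Gelfand--MacPherson correspondence, $\Gr(d,h)/T \approx C_d$ as $\Sigma$-varieties: both are the quotient of the $d \times h$ matrices by $GL_d \times \Gm^h$.

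\begin{lemma} \label{good}
The $N$-varieties $E$, $Z^{[2]}$ and $G_d$ are universally rational. The group $\Sigma$ acts faithfully on $Z/T$, and on $C_d$ if $2 \leq d \leq h-4$. The group $N$ acts generically freely on $E$, on $G_r \times G_s$, and on $Z^{[2]} \times G_d$ if $h/d$ is odd.
\end{lemma}

\begin{proof}
A twist of $E$ is an $E_L$-torsor, so it is trivial and rational. By (\ref{half}), a twist of $Z^{[2]}$ is then a trivial $Z_L$-torsor. The torus $Z_L$ is rational, being the Weil restriction of a one-dimensional torus from the \'etale algebra corresponding to the unordered pairs $\{i,j\}$.

The twist of $G_d$ by $(L,\alpha)$ is the twist of $\Gr(d,h)$ by a $PGL_h$-torsor of class $(h/d)\alpha$. This class is killed by $d$ and its index divides $h$, so its index divides $d$. Hence the torsor comes from $PGL_d$, acting diagonally on $\C^h=(\C^d)^{h/d}$. The graphs of linear maps $\C^d \rightarrow (\C^d)^{h/d-1}$ form an open subset of $\Gr(d,h)$ which is a linear representation of $PGL_d$. So the twist is rational.

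A permutation fixing all the $T$-invariant monomials $z_{ij}z_{jk}z_{ki}$ preserves all $3$-subsets, and so is trivial. If $2 \leq d \leq h-4$, a $3$-cycle fixes at least $d+1$ of the points of a configuration in $\PP^{d-1}$, and so acts non-trivially on $C_d$. This gives faithfulness, because a non-trivial normal subgroup of $\Sigma$ contains the $3$-cycles.

Finally, $T$ acts freely on $E$. Its generic stabilizers on $Z^{[2]}$ and $G_d$ are its $2$-torsion and its $(h/d)$-torsion. So $T$ acts generically freely on each of the three listed varieties. Their quotients by $T$ dominate $Z/T$ or $C_{\min(r,s)}$, on which $\Sigma$ acts faithfully.
\end{proof}

Diagonalize the first of two matrices, and split the second into its diagonal and off-diagonal parts. By lemma~\ref{noname} this gives the description of Procesi and Formanek
\begin{equation} \label{start}
X_h \approx E/N \times \A^{2h}.
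\end{equation}
The next lemma frees the symmetric half of $E$. For odd $h$ it is a variant of a result of Lorenz, Reichstein, Rowen and Saltman \cite[Prop. 4.1]{LRRS}. The point is that it persists for even $h$, once a Grassmannian has taken care of the prime $2$.

\begin{lemma} \label{free}
Let $d$ be the largest power of $2$ dividing $h$, and assume that $d \leq 4$. Then
\[
X_h \approx (Z^{[2]} \times G_d)/N \times \A^k \qquad \text{with} \qquad k = \tfrac{1}{2}h(h+3)-d(h-d).
\]
\end{lemma}

\begin{proof}
The value of $k$ is forced by the dimensions. Let $d \leq 2$. Then $\dim G_d \leq 2h$, so (\ref{start}) and lemma~\ref{noname} give $X_h \approx (E \times G_d)/N \times \Ab$. Since $N$ acts generically freely on $Z^{[2]} \times G_d$, the generic fibre of
\[
(E \times G_d)/N \dashrightarrow (Z^{[2]} \times G_d)/N
\]
is a torsor under the quasi-trivial torus $R_L$, and so is rational.

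For $d=4$ the dimension $4h-16$ of $G_4$ is too large for this argument. We treat this case in section~\ref{four}.
\end{proof}

\begin{theorem} \label{config}
Assume that $p \geq 3$, or that $p=2$ and either $h$ is odd or $r \in \{2,4\}$. Then
\[
X_{h,p} \approx (C_r \times C_s)/\Sigma \times \Ab .
\]
\end{theorem}

\begin{proof}
We first show that $X_{h,p} \approx (G_r \times G_s)/N \times \Ab$, using lemmas~\ref{noname} and~\ref{good}. Note that $\dim (G_r \times G_s) \leq h^2/2$.

If $p \geq 3$, then $X_{h,p} \approx E/N \times \A^k$ with $k > h^2$, and we can exchange $E$ for $G_r \times G_s$. If $h$ is odd, then lemma~\ref{free} applies with $d=1$ and $k > h^2/2$, and we can exchange $Z^{[2]} \times G_1$ for $G_r \times G_s$. If $r \in \{2,4\}$, then lemma~\ref{free} applies with $d=r$ and $k > h^2/4 \geq \dim G_s$. Therefore
\[
X_h \approx (Z^{[2]} \times G_r \times G_s)/N \times \Ab \approx (G_r \times G_s)/N \times \Ab .
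\]

By lemma~\ref{class}, $(G_r \times G_s)/N \approx \PP^{h-1}(rc_r-sc_s)$ over the function field of $(C_r \times C_s)/\Sigma$, where $c_d$ is the class defined by $\Gr(d,h) \dashrightarrow C_d$. This torsor maps equivariantly to $\Gr(d,h)_L$, so the twist of $\Gr(d,h)$ by $(L,c_d)$ has a rational point. The Pl\"ucker embedding maps that twist into a Severi--Brauer variety of class $dc_d$. Hence
\begin{equation} \label{killed}
dc_d=0.
\end{equation}
So $rc_r-sc_s=0$, and $(G_r \times G_s)/N \approx (C_r \times C_s)/\Sigma \times \A^{h-1}$.
\end{proof}

\section{Lagrangian subspaces and sizes $h \equiv 4$ mod $8$} \label{four}

In this section $h=4s$ with $s \geq 3$ odd, and we complete the proof of lemma~\ref{free}. We will have $3h$ free variables. This is too few for $G_4$ in general, but exactly enough for $h$ points on a Severi--Brauer threefold.

Let $\overline{E}$ be the quotient of $E$ by the subtorus $\Gm^h$ of arrays $y_{ij}=u_i$. This subtorus meets $T$ trivially. Put
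\[
\Theta = \overline{E}/T, \qquad \overline{Z}=Z/T, \qquad \overline{R} = R/\{ (\lambda t_it_j) \}.
\]
The map (\ref{half}) induces an exact sequence of tori with $\Sigma$-action
\[
1 \longrightarrow \overline{R} \longrightarrow \Theta \overset{\pi}{\longrightarrow} \overline{Z} \longrightarrow 1 .
\]
Indeed, if $y_{ij}/y_{ji}=t_i/t_j$ then $(y_{ij}/t_i)$ is symmetric, and $(u_iv_j)$ is symmetric exactly when $u$ and $v$ are proportional. We have $\dim \overline{R} = h(h-3)/2$.

The group $\Sigma$ acts faithfully on $\Theta$, and the kernel of $E/T \rightarrow \Theta$ has quasi-trivial twists. So (\ref{start}) improves to
\begin{equation} \label{three}
X_h \approx \Theta/\Sigma \times \A^{3h}.
\end{equation}
The same compression underlies Nicole Lemire's bound $h^2-3h+1$ for the essential dimension of $PGL_h$, see \cite{Lemire}.

For any field $F$ and \'etale algebra $L$ of degree $h$, the quotient maps $\overline{E} \rightarrow \Theta$ and $Z \rightarrow \overline{Z}$ have connecting homomorphisms
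\[
\alpha : \Theta_L(F) \longrightarrow \Br(L/F) \qquad \text{and} \qquad \zeta : \overline{Z}_L(F) \longrightarrow \Br(L/F).
\]
We write $\alpha_2$ and $\zeta_2$ for their $2$-primary parts. The values of these have index dividing $4$.

\begin{lemma} \label{connecting}
The following hold for all $F$ and $L$.
\begin{enumerate}
\item $\alpha$ is surjective, and $\zeta \circ \pi = 2\alpha$.
\item $\zeta_2(z)$ has index at most $2$ for all $z$. Consequently $\zeta_2 = s\zeta$.
\item If $\zeta_2(z)=0$, then $z=\pi(\theta)$ for some $\theta \in \Theta_L(F)$ with $\alpha_2(\theta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $(E/T)_L(F)$ maps onto both $\Theta_L(F)$ and $\Br(L/F)$, because $(\Gm^h)_L$ and $E_L$ are quasi-trivial. These maps are compatible with $\alpha$, and (\ref{half}) restricts to squaring on $T$.

(2) For $z \in Z$ and an unordered pair $\{i,j\}$, the point $[z_{ij}e_i+e_j]=[e_i+z_{ji}e_j]$ of $\PP^{h-1}$ depends $N$-equivariantly on $(z,\{i,j\})$. Hence, for $z \in \overline{Z}_L(F)$, the variety $\PP^{h-1}(\zeta(z))$ has a point over the \'etale algebra of unordered pairs. The degree of this algebra is $h(h-1)/2 \equiv 2$ mod $4$. For the last claim, note that $s$ is odd and kills the odd part of $\Br(L/F)$.

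(3) By (1), there is a $\theta'$ such that $\alpha(\theta')$ has odd order and $2\alpha(\theta')=\zeta(z)$. Then $z\pi(\theta')^{-1}$ lies in the kernel of $\zeta$, so it lifts to $Z_L(F)$. As $R_L$ is quasi-trivial, it lifts further to some $y \in E_L(F)$. Take for $\theta$ the product of $\theta'$ and the image of $y$.
\end{proof}

\begin{lemma} \label{lagrange}
For any $F$ and $L$, let $\kappa$ be the generic point of $\overline{R}_L$, so that $2\alpha(\kappa)=0$. Then the function field of the variety $\PP^3(\alpha(\kappa))$ over $F(\overline{R}_L)$ is purely transcendental over $F$.
\end{lemma}

\begin{proof}
Let $\Lag$ be the Lagrangian Grassmannian of the orthogonal sum of $h$ symplectic planes. We write vectors as $(v,w) \in \C^h \oplus \C^h$, where $(v_i,w_i)$ are the coordinates in the $i$-th plane. A general point of $\Lag$ is a graph $V_Y=\{ (Yw,w) \}$, with $Y$ a symmetric matrix. Let $\Fl = \{ (\ell,V)~|~\ell \subset V \}$ be the projectivized tautological bundle over $\Lag$. Put
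\[
\widetilde{H} = \{ (g_1,\hdots,g_h) \in GL_2^h~|~\det g_1 = \hdots = \det g_h \}, \qquad H = \widetilde{H}/\Gm .
\]
The group $H$ acts on $\Lag$ and $\Fl$. We write its elements as block matrices $\left[\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right]$ with diagonal $h \times h$ blocks. Let $B$ be the Borel subgroup $c=0$, so that $H/B=(\PP^1)^h$. The group $\Sigma$ acts on all of these objects.

\smallskip
{\em The action of $H$ on $\Lag$ is generically free.} An element fixes $V_Y$ exactly when
\[
aY+b = YcY+Yd .
\]
This system is linear in $(a,b,c,d)$. By semicontinuity it suffices to find one $Y$ for which all solutions are scalar. Take the adjacency matrix of the $h$-cycle with the extra edge $\{1,5\}$. Every vertex $k$ has two distinct neighbours $i$ and $j$. There are no cycles of length $3$ or $4$, so the $(i,j)$-entry of the system reads $c_k=0$. Then $b=0$, and $a_i=d_j$ whenever $i$ and $j$ are adjacent. The graph is connected and contains a $5$-cycle, so $a=d$ is scalar.

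\smallskip
{\em The quotient $\Fl_L/H_L$ is rational over $F$.} The line $\ell_0$ spanned by $((1,\hdots,1),0)$ is fixed by $\Sigma$ and has a dense $H$-orbit in $\PP^{2h-1}$. Its stabilizer $H_0$ consists of the elements with $c=0$ and with $a$ and $d$ scalar. A general Lagrangian containing $\ell_0$ is, modulo $\ell_0$, the graph of a symmetric map from $W=\{ \sum w_i=0 \}$ to $W^* = \C^h/\C(1,\hdots,1)$. In other words, it is a quadratic form on $W$. The group $H_0$ acts on these forms by scaling and by adding linear combinations of the $w_i^2$. So, $\Sigma$-equivariantly,
\[
\Fl/H \approx \PP \big( \Sym^2 W^*/\langle w_1^2,\hdots,w_h^2 \rangle \big).
\]
The twist of the right hand side by $L$ is a projective space.

\smallskip
{\em The Brauer class.} Let $K=F(\Lag_L/H_L)$, and let $\delta \in \Br(K)$ be the image of the generic $H_L$-torsor under the connecting map of the central extension $\widetilde{H}_L \rightarrow H_L$. An $\widetilde{H}_L$-equivariant vector bundle on $\Lag_L$ on which $\Gm$ acts with weight $j$ gives a Severi--Brauer variety of class $j\delta$ over $K$. The tautological bundle gives $\Fl_L/H_L \approx \PP^{h-1}(\delta)$. The common determinant is a character of weight $2$, so $2\delta=0$. Thus the index of $\delta$ divides $4$.

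The generic fibre of $\Lag_L/B_L \dashrightarrow \Lag_L/H_L$ is a twist of $(H/B)_L$. It is therefore $\Res_{K \otimes L/K} Q$ for a conic $Q$ over $K \otimes L$. This conic comes from a two-dimensional representation of weight one, so its class is the image of $\delta$.

An element of $B$ sends $Y$ to $(aY+b)d^{-1}$, where $ad$ is scalar. Hence deleting the diagonal of $Y$ gives $\Lag/B \approx \overline{R}$. The same element acts on the coordinate $w$ of $V_Y$ by $d$, and it multiplies the image of $Y$ in $\overline{E}$ by $(d_i/d_j)$. Both are the action of $d \in T$. It follows that $\delta$ becomes $\alpha(\kappa)$ over $F(\overline{R}_L)$.

\smallskip
The conic $Q$ splits over the function field of $\PP^3(\delta)$. Using (\ref{SB}), we obtain
\[
\PP^3(\alpha(\kappa)) \approx \PP^3(\delta) \times_K \Res_{K \otimes L/K} Q \approx \PP^3(\delta) \times \A^h \approx \PP^{h-1}(\delta) \times \A^4 .
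\]
The last variety is birational to $\Fl_L/H_L \times \A^4$, which is rational over $F$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{free} for $d=4$]
Put $F_0=\C(\Theta)^{\Sigma}$ and $F=\C(C_4)^{\Sigma}$. Each carries an \'etale algebra $L$, and these algebras agree over
\[
F_1 = \C(\Theta \times C_4)^{\Sigma} = F_0((C_4)_L) = F(\Theta_L).
\]
Let $\theta \in \Theta_L(F_0)$ be the tautological point. Over $F_1$ it is the generic point of the $F$-torus $\Theta_L$.

The $F_0$-variety $P=\PP^3(\alpha_2(\theta))$ is split by $L$. So $M=\Res_{L/F_0} (P \otimes L)$ is rational over $F_0$, of dimension $3h$. By (\ref{three}) we have $X_h \approx M$. Now $M$ is a twist of $(\PP^3)^h$ by a $(\Sigma \times PGL_4)$-torsor, so it has a dominant rational map to $(C_4)_L$.

The generic configuration, defined over $F$, is an $L$-point of a Severi--Brauer threefold $P'=\PP^3(\gamma)$. In particular $\gamma$ is a $2$-primary element of $\Br(L/F)$. The generic fibre of $M \dashrightarrow (C_4)_L$ is the $F_1$-variety of isomorphisms $P' \rightarrow P$. This is an open subset of $\PP^{15}(\alpha_2(\theta)-\gamma)$. By lemma~\ref{connecting}(1) we can write $\gamma=\alpha_2(\theta_0)$ with $\theta_0 \in \Theta_L(F)$. Translation by $\theta_0$ is an $F$-automorphism of $\Theta_L$. Hence
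\[
X_h \approx \PP^{15}(\alpha_2(\theta\theta_0^{-1})) \approx \PP^{15}(\alpha_2(\theta)) \approx \PP^3(\alpha_2(\theta)) \times \A^{12},
\]
where the Severi--Brauer varieties are taken over $F(\Theta_L)$.

Let $z=\pi(\theta)$ be the generic point of $\overline{Z}_L$ and put $F'=F(\overline{Z}_L)$. By lemma~\ref{connecting}(2) there is a conic $Q'=\PP^1(\zeta_2(z))$ over $F'$. Since $\zeta_2(z)=2\alpha_2(\theta)$, it splits over the function field of $\PP^3(\alpha_2(\theta))$. So
\[
X_h \approx \big( \PP^3(\alpha_2(\theta)) \times_{F'} Q' \big) \times \A^{11}.
\]
Over $F''=F'(Q')$, lemma~\ref{connecting}(3) gives a point $\theta_1 \in \pi^{-1}(z)$ with $\alpha_2(\theta_1)=0$. Then $\kappa=\theta\theta_1^{-1}$ is the generic point of $\overline{R}_L$ over $F''$, and $\alpha_2(\theta)=\alpha(\kappa)$. By lemma~\ref{lagrange}, applied over $F''$, we get $X_h \approx Q' \times \A^j$ with $j=h(h-3)/2+14$. As $j \geq h-2$, formula (\ref{SB}) gives
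\begin{equation} \label{almost}
X_h \approx \PP^{h-1}(\zeta_2(z)) \times \Ab ,
\end{equation}
where the Severi--Brauer variety is taken over $F'$.

On the other hand, $F'=\C(\overline{Z} \times C_4)^{\Sigma}$. By lemmas~\ref{class} and~\ref{connecting}(2),
\[
(Z^{[2]} \times G_4)/N \approx \PP^{h-1}(s\zeta(z)-2c_4) = \PP^{h-1}(\zeta_2(z)-2c_4).
\]
The class $c_4$ comes from $\Br(L/F)$, where it is killed by $4$ by the Pl\"ucker argument given for (\ref{killed}). So lemma~\ref{connecting}(1) gives $2c_4=\zeta_2(z_0)$ for some $z_0 \in \overline{Z}_L(F)$. Translating by $z_0$, we find $(Z^{[2]} \times G_4)/N \approx \PP^{h-1}(\zeta_2(z))$. Together with (\ref{almost}), this proves the lemma.
\end{proof}

\section{From point configurations back to matrices}

In this section we finish the proof of theorem~\ref{product}. The idea is to move the $h$ points from $\PP^{r-1} \times \PP^{s-1}$ to $\PP^{h-1}=\PP(\C^r \otimes \C^s)$, where they are the eigenlines of a single matrix.

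The Kronecker product embeds $T_r \times T_s$ in $T_h$. The quotient $\Kl$ is a torus of dimension $(r-1)(s-1)$ with an action of $\Sigma_r \times \Sigma_s$. We need a theorem of Alexander Klyachko, see \cite[\S 6.3]{Vosk} or \cite[Thm. 2.1]{FvG}: if $L'$ and $L''$ are \'etale algebras of coprime degrees over an infinite field, then the torus $(L' \otimes L'')^*/L'^*L''^*$ is rational. In our terms, $\Kl$ is universally rational.

\begin{lemma} \label{segre}
There is an $(N_r \times N_s)$-equivariant birational equivalence
\[
\PP(\C^r \otimes \C^s) \approx \PP^{r-1} \times \PP^{s-1} \times \Kl ,
\]
where the action on $\Kl$ is through $\Sigma_r \times \Sigma_s$.
\end{lemma}

\begin{proof}
The character lattice of $\Kl$ is the tensor product of the two root lattices. As $s \geq 3$, the group $\Sigma_r \times \Sigma_s$ acts faithfully on it. Let $F$ be the invariant field of $\Kl$, with its \'etale algebras $L'$ and $L''$ of degrees $r$ and $s$. The torsor over $F$ defined by $T_h \rightarrow \Kl$ has its class in the kernel of the sum map
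\[
\Br(L'/F) \times \Br(L''/F) \longrightarrow \Br(L' \otimes L''/F).
\]
This kernel is zero because $r$ and $s$ are coprime. So there is a $(\Sigma_r \times \Sigma_s)$-equivariant rational section $\sigma : \Kl \dashrightarrow T_h$. The required map is $(t,t',k) \mapsto (t \otimes t')\sigma(k)$.
\end{proof}

\begin{theorem} \label{back}
If $(C_r \times C_s)/\Sigma \times \A^k$ has dimension at least $h^2$, then it is birational to $X_r \times X_s \times \Ab$.
\end{theorem}

\begin{proof}
Put $G=PGL_r \times PGL_s$ and $G'=N_r \times N_s$. Let $\mathfrak{g}=\mathfrak{sl}_r \oplus \mathfrak{sl}_s$ and let $\mathfrak{t}$ be its diagonal subalgebra. Diagonalization gives
\[
(V \times \mathfrak{g})/G \approx (V \times \mathfrak{t})/G'
\]
for every $G$-variety $V$. By lemma~\ref{good}, the group $\Sigma \times G$ acts generically freely on $W=(\PP^{r-1} \times \PP^{s-1})^h$, with quotient $(C_r \times C_s)/\Sigma$. So
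\[
(C_r \times C_s)/\Sigma \times \A^{\dim \mathfrak{g}} \approx (W \times \mathfrak{g})/(\Sigma \times G) \approx (W \times \mathfrak{t})/(\Sigma \times G').
\]
The twists of $\Kl^h$ by $(\Sigma \times G')$-torsors are Weil restrictions of twists of $\Kl$. Hence $\Kl^h \times \C^h$ is universally rational, where $\Sigma$ permutes the factors and $G'$ acts trivially on $\C^h$. By lemmas~\ref{noname} and~\ref{segre},
\[
(C_r \times C_s)/\Sigma \times \Ab \approx \big( (\PP^{h-1})^h \times \C^h \times \mathfrak{t} \big)/(\Sigma \times G').
\]
A general matrix in $M_h(\C)$ is the same as an unordered set of $h$ eigenlines with their eigenvalues. So the right hand side is birational to
\[
(M_h(\C) \times \mathfrak{t})/G' \approx (M_h(\C) \times \mathfrak{g})/G,
\]
a variety of dimension exactly $h^2$. As a representation of $G$,
\[
M_h(\C) \oplus \mathfrak{g} = \mathfrak{sl}_r^{\oplus 2} \oplus \mathfrak{sl}_s^{\oplus 2} \oplus \big( \C \oplus (\mathfrak{sl}_r \otimes \mathfrak{sl}_s) \big).
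\]
The action on the first two summands is generically free, and the last summand has dimension larger than $4$. Since $X_r \approx \mathfrak{sl}_r^{\oplus 2}/PGL_r \times \A^2$, and likewise for $s$, lemma~\ref{noname} shows that the quotient is birational to $X_r \times X_s \times \Ab$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{product}]
If $h$ is a prime power, the statement is $X_{h,p} \approx X_h \times \Ab$. Otherwise write $h=rs$ with $r,s>1$ coprime, where $r$ is the largest power of $2$ dividing $h$ if $h$ is even. The hypothesis of theorem~\ref{config} is satisfied. As $\dim X_{h,p} > h^2$, theorem~\ref{back} gives $X_{h,p} \approx X_r \times X_s \times \Ab$. Each of $r$ and $s$ is odd or a power of $2$, so we conclude by induction.
\end{proof}

For example, when $h=6$ section~\ref{four} is not needed, and the proof is the chain
\[
X_6 \approx (E \times G_2)/N \times \A^4 \approx (Z^{[2]} \times G_2)/N \times \A^{19} \approx (G_2 \times G_3)/N \times \A^{25}
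\]
\[
\approx (C_2 \times C_3)/\Sigma_6 \times \A^{30} \approx X_2 \times X_3 \times \A^{22} \approx \A^{37}.
\]

\section{Counting variables for sizes $5$ and $7$}

The affine space in theorem~\ref{product} is large, so it can absorb a factor which is only known to be stably rational. For this we need an effective form of the theorem of Bessenrodt and Le Bruyn \cite{BessLB}. As in Esther Beneish's proof of that theorem \cite{Beneish}, we induce from the normalizer of a Sylow subgroup and compare with the norm one torus.

Let $h=q \in \{5,7\}$ and $m=(q-2)!$. Let $F=\C(x_1,\hdots,x_q)^{\Sigma}$, with its \'etale algebra $L$. Let $\Gamma = \mathbb{F}_q \rtimes \mathbb{F}_q^* \subset \Sigma$ be the affine group, and let $F'$ be its fixed field, which has degree $m$ over $F$. The permutation lattice $U=\Z[\mathbb{F}_q]$ fits in two exact sequences
\begin{equation} \label{lattices}
0 \rightarrow A \rightarrow U \rightarrow \Z \rightarrow 0, \qquad 0 \rightarrow \Z \rightarrow U \rightarrow A^{\vee} \rightarrow 0 .
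\end{equation}
Here $A$ is the character lattice of $T$, and $A^{\vee}$ is that of $T^1=\{ t \in \Gm^q~|~t_1 \cdots t_q=1 \}$. Let $\xi$ be a primitive $q$-th root of unity. As $\Gamma$-lattices, $A^{\vee}$ is $\Z[\xi]$ and $A$ is the ideal $\mathfrak{p}=(1-\xi)$.

Let $\omega$ be a primitive $(q-1)$-th root of unity. Then $O=\Z[\omega]$ is a principal ideal domain of rank two over $\Z$. Fix the generator $g=2$ of $\mathbb{F}_5^*$, resp. $g=3$ of $\mathbb{F}_7^*$. We make $O$ into a $\Gamma$-lattice by letting the translations act trivially and $g$ act by $\omega$. Let $S$ be the $F'$-torus with character lattice $O$. Its torsors are killed by $q-1$. It is rational, as are all two-dimensional tori by a theorem of Voskresenskii \cite[\S 4.9]{Vosk}. The torus $\Pi'=\Res_{L \otimes F'/F'} S$, with character lattice $U \otimes O$, has the same two properties.

\begin{lemma} \label{cyclo}
Over $F'$ there is an embedding of tori $T_L \subset \Pi'$ with $\Pi'/T_L \approx T^1_L \times \A^2$.
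\end{lemma}

\begin{proof}
Put
\[
\eta = \xi-\xi^{-1} \quad (q=5), \qquad \eta = (1+g)(\xi-\xi^{-1}) = \xi(1+\xi^2)(1-\xi^3) \quad (q=7),
\]
where $g$ acts by $\xi \mapsto \xi^g$. Then $\eta$ generates the ideal $\mathfrak{p}$, and it is killed by $g^2+1$, resp. $g^2-g+1$. Therefore
\[
\phi : U \otimes O \longrightarrow \mathfrak{p}, \qquad e_i \otimes \omega^j \mapsto \xi^i g^j(\eta)
\]
is a well defined surjection of $\Gamma$-lattices. It gives the embedding, and $\Pi'/T_L$ has character lattice $\Lambda=\ker \phi$.

Let $\Lambda_0=\Lambda \cap (A \otimes O)$. We have a $\Gamma$-equivariant exact sequence of $\Z[\xi]$-modules
\[
0 \longrightarrow \Lambda_0 \longrightarrow \mathfrak{p} \otimes_{\Z} O \longrightarrow \mathfrak{p}^2 \longrightarrow 0 .
\]
Multiplication by $\omega$ on $O$ has determinant one. So the second exterior power of the middle term over $\Z[\xi]$ is $\mathfrak{p}^2$, equivariantly. Taking determinants gives $\Lambda_0 \simeq \Z[\xi] = A^{\vee}$. The quotient $\Lambda/\Lambda_0$ is a non-zero $\Gamma$-sublattice of $O$. It is therefore an ideal, and so is isomorphic to $O$. We obtain an exact sequence
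\[
1 \longrightarrow S \longrightarrow \Pi'/T_L \longrightarrow T^1_L \longrightarrow 1 .
\]
The sum of all translations is central in $\Z\Gamma$. It kills $\Lambda_0$ and acts as $q$ on $\Lambda/\Lambda_0$. It thus defines a homomorphism $\Pi'/T_L \rightarrow S$ which restricts to the $q$-th power on $S$. So the generic fibre of our sequence is an $S$-torsor killed by $q$. It is also killed by $q-1$, and hence trivial.
\end{proof}

\begin{theorem} \label{level}
The varieties $X_5 \times \A^{55}$ and $X_7 \times \A^{1673}$ are rational.
\end{theorem}

\begin{proof}
Let $\Pi$, $\widetilde{T}$ and $\widetilde{T}^1$ be the Weil restrictions from $F'$ to $F$ of $\Pi'$, $T_L$ and $T^1_L$. Then $\Pi$ is rational of dimension $2qm$, and $T_L \subset \widetilde{T} \subset \Pi$. Lemma~\ref{cyclo} gives
\[
\Pi/\widetilde{T} \approx \widetilde{T}^1 \times \A^{2m}.
\]
Let $J$ be the kernel of the augmentation $\Z[\Sigma/\Gamma] \rightarrow \Z$. The tori $\Jt=\widetilde{T}/T_L$ and $\Jt^1=\widetilde{T}^1/T^1_L$ have character lattices $A \otimes J$ and $A^{\vee} \otimes J$. The Sylow $q$-subgroup $\mathbb{F}_q$ of $\Sigma$ has normalizer $\Gamma$, so it fixes exactly one point of $\Sigma/\Gamma$. Hence $J$ is free over $\Z[\mathbb{F}_q]$, and so are its dual and their tensor products with any lattice.

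Torsors under $T_L$, $T^1_L$ and $\widetilde{T}$ are killed by $q$. The generic fibres of $\widetilde{T} \rightarrow \Jt$ and $\widetilde{T}^1 \rightarrow \Jt^1$ become trivial after tensoring with $F'$. So they are also killed by $m$, which is prime to $q$. It follows that
\[
\widetilde{T} \approx \Jt \times T_L \qquad \text{and} \qquad \widetilde{T}^1 \approx \Jt^1 \times T^1_L .
\]
The generic fibre of $\Pi/T_L \rightarrow \Pi/\widetilde{T}$ is a $\Jt$-torsor induced from a $\widetilde{T}$-torsor, so it is killed by $q$. It is also killed by $(q-1)!$, since $\Jt$ is quasi-trivial over the fixed field of $\mathbb{F}_q$. Therefore
\begin{equation} \label{pieces}
\Pi/T_L \approx \Jt \times \Jt^1 \times T^1_L \times \A^{2m}.
\end{equation}

Now tensor the sequences (\ref{lattices}) with $J$. The resulting sequences split over $\Sigma_{q-1}$, as (\ref{lattices}) do, and over $\mathbb{F}_q$, by freeness. These subgroups have coprime indices, so the sequences split over $\Sigma$. Thus
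\[
(A \otimes J) \oplus J \simeq U \otimes J \simeq (A^{\vee} \otimes J) \oplus J .
\]
The torus with character lattice $J$ is $(\Res_{F'/F}\Gm)/\Gm$, which is rational. So $\Jt \times \A^{m-1} \approx \Jt^1 \times \A^{m-1}$. Moreover $\Jt \times \A^{q-1} \approx \widetilde{T}$ is rational, and $q \leq m$. Hence both $\Jt \times \A^{2m}$ and $\Jt^1 \times \A^{2m}$ are rational over $F$, and (\ref{pieces}) becomes $\Pi/T_L \approx T^1_L \times \Ab$.

Let $E$ again be the torus of off-diagonal arrays, now of size $q$, and consider $(E_L \times \Pi)/T_L$. Its generic fibre over $E_L/T_L$ is a $\Pi$-torsor killed by $q$ and by $q-1$. Its generic fibre over $\Pi/T_L$ is an $E_L$-torsor. Both are trivial, so
\[
E_L/T_L \times \A^{2qm} \approx T^1_L \times \Ab .
\]
The field $F(T^1_L)=\C(T^1 \times \C^q)^{\Sigma}$ is rational over $\C(T^1)^{\Sigma}$ by lemma~\ref{noname}. The latter field is generated over $\C$ by the first $q-1$ elementary symmetric functions, and so is rational. Finally, taking $x_1,\hdots,x_q$ to be the eigenvalues of the first matrix, we have $X_q \approx E_L/T_L \times \A^q$ over $\C$. So $X_q \times \A^{(2m-1)q}$ is rational, and $(2m-1)q$ equals $55$, resp. $1673$.
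\end{proof}

\section{Rational components for $\Gamma_0$ and $B_3$}

We now return to representations.

\begin{proof}[Proof of theorem~\ref{main}]
By theorem~\ref{quiver} the component is birational to $X_{h,p}$. For $h=1$ this is an affine space. So let $h>1$ divide $420$, in which case $p \geq 2$. Since $8$ does not divide $h$, theorem~\ref{product} shows that $X_{h,p}$ is birational to the product of an affine space and of distinct varieties among $X_2,X_3,X_4,X_5,X_7$.

The first three are rational by \cite{Procesi,Formanek3,Formanek4}, and $X_5$ is rational by \cite[Thm. A]{Belmans}. We need the last result only when $h=5$. Indeed, for larger multiples of $5$ the rational factors together have dimension at least $101-26=75$, and theorem~\ref{level} applies. This settles the divisors of $60$.

If $7$ divides $h$, we are left with $X_{h,p} \approx X_7 \times \Ab$. By theorem~\ref{level} this is rational as soon as its dimension is at least $50+1673=1723$. The condition is automatic for $h \geq 42$, since $42^2+1=1765$. The only divisors of $420$ that remain are $7,14,21,28$ and $35$.

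To see that finitely many components remain, we may assume $b \leq a$. Then
\[
\dim \wis{iss}_{\beta}~\Gamma_0 - 1 = b(a-b)+x(b-x)+y(b-y)+z(b-z).
\]
The four terms are non-negative, and they are not all zero because $p \geq 2$. A non-zero term is at least $b-1 \geq n/3-1$. So a bound on the dimension bounds $n$.

Finally, for $\beta=(2h,h;h,h,h)$ the component contains simples and has dimension $h^2+1$. It is therefore birational to $X_h$ itself.
\end{proof}

For $h=6$ this last component is the one from the first lines of the paper. The same family shows that rationality of all components containing simples is equivalent to rationality of all $X_h$.

The group $\Gamma_0$ is the quotient of $B_3=\langle \sigma_1,\sigma_2 \rangle$ by its center, which is generated by $(\sigma_1\sigma_2)^3$. Multiplying the action of both $\sigma_i$ by $\lambda \in \C^*$ gives a map
\[
\wis{iss}_{\beta}~\Gamma_0 \times \C^* \longrightarrow \wis{iss}_n~B_3 ,
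\]
and we write $\wis{iss}_{\beta}~B_3$ for the closure of its image. By Schur's lemma, every simple $B_3$-representation lies in one of these images.

\begin{theorem} \label{braid}
Let $\beta=(a,b;x,y,z)$ satisfy one of the two conditions of theorem~\ref{main}. If $a \not= b$ and $x,y,z$ are not all equal, then $\wis{iss}_{\beta}~B_3$ is rational. In all cases it admits a dominant rational map, of finite degree dividing $6$, from an affine space.
\end{theorem}

\begin{proof}
The central generator acts by $\lambda^6$. So two pairs $(V,\lambda)$ and $(V',\lambda')$, with $V$ and $V'$ simple, give isomorphic representations exactly when $\lambda = \epsilon\lambda'$ for some $\epsilon \in \mu_6$ and $V'$ is the twist of $V$ by the character $\sigma_i \mapsto \epsilon$. The degree of the map onto $\wis{iss}_{\beta}~B_3$ is therefore the order of the stabilizer of $\beta$ in $\mu_6$. Twisting by $-1$ interchanges $a$ and $b$, and twisting by a primitive third root of unity permutes $x,y,z$ cyclically. The result now follows from theorem~\ref{main}.
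\end{proof}

For instance, the component of $24$-dimensional $B_3$-representations with $\beta=(12,12;12,6,6)$ has a parametrization of degree two, and the component of $30$-dimensional representations with $\beta=(18,12;12,12,6)$ is rational of dimension $110$. We do not decide rationality of $\wis{iss}_{\beta}~B_3$ when the stabilizer of $\beta$ is non-trivial.

\end{document}
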